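\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{thmtools,thm-restate}
\usepackage{times}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\dH}{d_{\mathcal{H}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Bf}{\mathfrak{B}}
\newcommand{\Cf}{\mathfrak{C}}
\newcommand{\bb}{\mathbf{b}}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\title{Absolutely minimal Lipschitz extensions and convex bicombings in injective metric spaces}
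\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A metric space is injective when Lipschitz maps into it can always be extended without increasing their Lipschitz constant. An extension is absolutely minimal when, in addition, its Lipschitz constant on an open set can never be lowered by a modification inside that set. Such extensions are known to exist for real-valued maps and, by work of Naor and Sheffield, for maps from locally compact length spaces to metric trees.

We prove that \emph{every} bounded Lipschitz map from a closed subset of a length space to an injective metric space has an absolutely minimal Lipschitz extension. Neither space is assumed to be locally compact, separable or finite dimensional. Among bounded complete targets, only the injective ones have this property. We also prove that \emph{every} injective metric space admits a consistent, reversible and convex geodesic bicombing, which answers a question of Descombes and Lang for this class of spaces.

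Both results follow from one selection theorem. We regard the family of all Lipschitz extensions as a single map into a hyperspace, which resembles the description of Hausdorff geodesics by M\'emoli and Wan. We then shrink this map while preserving a maximum principle, and show that the process can only stop at a single-valued map.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

Absolutely minimal Lipschitz extensions were introduced by Aronsson \cite{Aro67} in order to single out, among the extensions of a function with least Lipschitz constant, those which are also optimal locally. Let $X$ be a length space, $Y\subseteq X$ a nonempty closed set, and $f:Y\to Z$ a Lipschitz map into a metric space. Write $\Lip_S(u)$ for the Lipschitz constant of a map $u$ on a set $S$. An extension $u:X\to Z$ of $f$ is an \emph{absolutely minimal Lipschitz extension} (AMLE) if $\Lip_X(u)=\Lip_Y(f)$ and
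\begin{equation}\label{eq:amle}
\Lip_{\overline U}(u)=\Lip_{\partial U}(u)\qquad\text{for every open set }U\subseteq X\setminus Y.
\end{equation}
In that case no Lipschitz map which agrees with $u$ outside $U$ has a smaller Lipschitz constant on $U$.

Already the requirement $\Lip_X(u)=\Lip_Y(f)$ restricts the target. A nonempty metric space $Z$ is \emph{injective} if every $1$-Lipschitz map from a subset of a metric space to $Z$ extends to a $1$-Lipschitz map on the whole space. Examples are the spaces $\ell_\infty(I)$, complete $\R$-trees, and finite $\mathrm{CAT}(0)$ cube complexes with the piecewise $\ell_\infty$ metric. Moreover, every metric space has an injective hull \cite{Isb64}, and these hulls have become a standard tool in geometric group theory \cite{Lan13,Hae23}. Injective spaces are thus the natural class of targets for which to ask whether AMLEs exist on all length spaces.

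\subsection{Known results on extensions and bicombings}

For $Z=\R$ the theory is well developed; see the survey \cite{ACJ04}. On bounded Euclidean domains, existence is due to Aronsson \cite{Aro67} and uniqueness to Jensen \cite{Jen93}. Crandall, Evans and Gariepy \cite{CEG01} characterized AMLEs by comparison with cones. Existence on metric domains was studied by Mil'man \cite{Mil99} and by Juutinen \cite{Juu02}, who used Perron's method. Peres, Schramm, Sheffield and Wilson \cite{PSSW09} proved existence and uniqueness for bounded data on every length space.

Much less is known for other targets. Maps into $\ell_\infty(I)$ can be treated one coordinate at a time. Every injective space is a $1$-Lipschitz retract of some $\ell_\infty(I)$, but this does not solve the problem: a retraction may decrease the right-hand side of \eqref{eq:amle} and leave the left-hand side unchanged. The closest earlier work is that of Naor and Sheffield \cite{NS12}. They proved existence and uniqueness when $X$ is locally compact and $Z$ is a finite metric tree, and their introduction discusses the problem for more general targets. For general targets, Hirn and Le Gruyer \cite{HL14} constructed extensions which are absolutely minimal up to small errors. For Euclidean targets see \cite{SS12}. We know of no earlier existence theorem covering injective targets, even the injective hulls of finite metric spaces.

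A related problem concerns the choice of geodesics. A \emph{geodesic bicombing} selects a geodesic $\sigma_{xy}$ for each pair of points. It is \emph{convex} if the distance between any two selected geodesics is a convex function, and \emph{consistent} if subsegments of selected geodesics are selected (cf.\ Section~\ref{sec:geo}). Every injective space has a bicombing with the weaker \emph{conical} property \cite[Proposition 3.8]{Lan13}. With these spaces as their main examples, Descombes and Lang \cite{DL15} asked whether a conical bicombing can be improved to a convex one, and a convex one to a consistent convex one; see also \cite[Question 7.1]{BKS23} and the survey \cite[Section 5]{Hae23}. They achieved the first step for proper spaces, and the second for spaces whose bounded subsets have finite combinatorial dimension. For proper spaces with a conical bicombing, Basso \cite[Theorem 1.4]{Bas20} obtained a consistent bicombing in which the distance between two geodesics of equal length is convex. These existence results rely on compactness of balls, which injective spaces need not have.

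\subsection{Our results}

\paragraph{Absolutely minimal extensions.} Our main result is the following.

\begin{restatable}{thm}{thmamle}\label{thm:amle}
Let $X$ be a length space, $Y\subseteq X$ a nonempty closed set, $Z$ an injective metric space, and $f:Y\to Z$ a Lipschitz map. Assume that $f(Y)$ is bounded or that $\sup_{x\in X}d(x,Y)<\infty$. Then $f$ has an absolutely minimal Lipschitz extension.
\end{restatable}

The boundedness assumption holds automatically if $Y$ or $Z$ is bounded. In particular, the theorem contains the existence part of the theorem of Naor and Sheffield and removes local compactness from it. The class of targets is optimal in the sense that a bounded complete metric space satisfies the conclusion only if it is injective (cf.\ Corollary~\ref{coro:char}). Uniqueness fails in this generality (cf.\ Remark~\ref{rmk:nonunique}).

\paragraph{Convex bicombings.} The same method, applied on an interval, answers both questions of Descombes and Lang for all injective spaces.

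\begin{restatable}{thm}{thmbicombing}\label{thm:bicombing}
Every injective metric space admits a consistent, reversible and convex geodesic bicombing.
\end{restatable}

We prove more: any partial choice of geodesics which satisfies the obvious necessary conditions can be completed to such a bicombing (cf.\ Theorem~\ref{thm:extension}).

\paragraph{Selections of hyperspace-valued maps.} The set-valued maps in both proofs resemble those of M\'emoli and Wan \cite[Section 5.1]{MW21}. They showed that geodesics in the Hausdorff hyperspace of a compact space are exactly the sets swept out by closed families of Lipschitz curves, which they call Hausdorff displacement interpolations. In a geodesic space, the family of \emph{all} $\rho$-Lipschitz curves from $A$ to $B$, where $\rho=\dH(A,B)$, sweeps out Serra's geodesic \cite{Ser98}
\begin{equation}\label{eq:serra}
t\mapsto A^{t\rho}\cap B^{(1-t)\rho}.
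\end{equation}
Here $A^r$ is the closed $r$-neighborhood of $A$. Every other Hausdorff geodesic from $A$ to $B$ lies inside this one.

We use set-valued maps as a method of construction. We begin with \eqref{eq:serra} for two points, or with its analogue for the family of all optimal extensions of $f$, and descend through smaller and smaller set-valued maps. Along the way we preserve one property: if the map meets a test ball, which moves with the point of $X$, on the boundary of an open set, then it also meets that ball inside the set. A map with this property, whose values are intersections of balls, is called a \emph{tube}. A family of test balls is \emph{coherent} if its members have the same property with respect to each other and their radii can be increased by constants. The precise definitions are in Section~\ref{sec:tubes}.

\begin{restatable}{thm}{thmselection}\label{thm:selection}
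Let $X$ be a metric space, $Z$ an injective metric space, and $\Bf$ a coherent family of moving balls in $Z$ over $X$. Let $F_0$ be a $\Bf$-tube with $\sup_{x\in X}\diam\, F_0(x)<\infty$. Then there is a map $u:X\to Z$ such that $u(x)\in F_0(x)$ for all $x$ and $x\mapsto\{u(x)\}$ is a $\Bf$-tube.
\end{restatable}

Lipschitz selections of maps with such values are classical; see \cite{KKM00}. The content of Theorem~\ref{thm:selection} is that the selection inherits the maximum principle. The proof uses the Helly property of balls and combines two known devices. One is the local modification of Perron's method, as in \cite{Juu02}. The other is the halving of a minimal set by Chebyshev centers, from the fixed point theorems of Sine, Soardi and Baillon \cite{Sin79,Soa79,Bai88}. The new observation is that the first device yields exactly the property under which the second preserves tubes.

\paragraph{Miscellaneous results.} The method also gives the following.
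\begin{enumerate}
\item For bounded data, the AMLE can be chosen to depend on $f$ in a $1$-Lipschitz way for the uniform distance (Proposition~\ref{prop:stable}).
\item Equivariant data have equivariant AMLEs (Proposition~\ref{prop:equivariant}).
\item We characterize the geodesics of an injective space which belong to some consistent, reversible and convex bicombing (Corollary~\ref{coro:straight}).
\item Every such bicombing on a metric space extends to the injective hull (Corollary~\ref{coro:hull}).
\end{enumerate}

\subsection{Organization of the paper}
Section~\ref{sec:background} recalls the facts we need about length spaces, injective spaces and bicombings. Section~\ref{sec:selection} introduces tubes and proves Theorem~\ref{thm:selection}. Theorems~\ref{thm:amle} and~\ref{thm:bicombing} are proved in Sections~\ref{sec:amle} and~\ref{sec:bicombing}, which can be read independently of each other. Section~\ref{sec:discussion} lists what remains open.

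\section{Background material}\label{sec:background}

All metrics are denoted by $d$, and $B(z,r)$ is the \emph{closed} ball of radius $r\geq0$ about $z$. For an open set $V$ we have $\partial V=\overline V\setminus V$. The Lipschitz constant on a set with at most one point is $0$. For maps $u,v$ from a common set to $Z$ we write $d_\infty(u,v)\coloneqq\sup_x d(u(x),v(x))$.

\subsection{Length spaces}

A metric space is a \emph{length space} if the distance between any two points is the infimum of the lengths of the curves joining them. We use this assumption only through the following lemma.

\begin{lemma}[Minimum principle for two cones]\label{lm:cones}
Let $X$ be a length space, $W\subseteq X$ an open set, $p,p'\in X\setminus W$, $b,b'\geq0$ and $m\in\R$. Put $h\coloneqq b\,d(\cdot,p)+b'\,d(\cdot,p')$. If $h\geq m$ on $\partial W$, then $h\geq m$ on $W$.
\end{lemma}

\begin{proof}
By symmetry we may assume $b\geq b'$. Let $x\in W$ and $\eps>0$. Choose a curve from $x$ to $p$ of length at most $d(x,p)+\eps$. Since $p\notin W$, the curve passes through a point $x'\in\partial W$. Then
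\[
d(x,p)\geq d(x',p)+d(x,x')-\eps\quad\text{and}\quad d(x,p')\geq d(x',p')-d(x,x').
\]
Hence $h(x)\geq h(x')+(b-b')\,d(x,x')-b\eps\geq m-b\eps$. Let $\eps\to0$.
\end{proof}

\subsection{Injective metric spaces}

\begin{theorem}[Aronszajn--Panitchpakdi \cite{AP56}]\label{thm:AP}
A nonempty metric space $Z$ is injective if and only if every family of closed balls $\{B(z_i,r_i)\}_{i\in I}$ in $Z$ with $d(z_i,z_j)\leq r_i+r_j$ for all $i,j\in I$ has a common point.
\end{theorem}

In particular, in an injective space
\begin{equation}\label{eq:meet}
B(z,r)\cap B(z',r')\neq\emptyset\quad\Longleftrightarrow\quad d(z,z')\leq r+r'.
\end{equation}

\begin{definition}[Admissible sets]
A subset of $Z$ is \emph{admissible} if it is nonempty and is the intersection of a nonempty family of closed balls. The collection of admissible sets is denoted by $\A(Z)$.
\end{definition}

Admissible sets are closed and bounded, so $\A(Z)$ is a subspace of the Hausdorff hyperspace of $Z$. It contains all singletons. The Hausdorff distance is denoted by $\dH$.

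\begin{lemma}[Helly property]\label{lm:helly}
Let $Z$ be injective. If the members of a nonempty family of admissible sets intersect pairwise, then the intersection of the family is admissible, and in particular nonempty.
\end{lemma}

\begin{proof}
Write each member as an intersection of closed balls. Any two of the balls that occur have a common point, so Theorem~\ref{thm:AP} applies to all of them at once.
\end{proof}

\paragraph{Injective hulls.} Every nonempty metric space $M$ is a subspace of an injective space $E(M)$, its \emph{injective hull}, whose points satisfy
\begin{equation}\label{eq:hull}
d(z,x)=\sup_{v\in M}\big(d(x,v)-d(z,v)\big)\qquad\text{for all }z\in E(M),\ x\in M;
\end{equation}
see \cite{Isb64} and \cite[Section 3]{Lan13}. We will also use the following fixed point theorem once.

\begin{theorem}[{\cite[Proposition 1.2]{Lan13}}]\label{thm:fixed}
A group acting by isometries on an injective metric space with bounded orbits has a fixed point.
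\end{theorem}

\subsection{Geodesics and bicombings}\label{sec:geo}

A \emph{geodesic} in $Z$ is a curve $\gamma:[0,1]\to Z$ with $d(\gamma(s),\gamma(t))=|s-t|\,d(\gamma(0),\gamma(1))$ for all $s,t$. Constant curves are allowed. By the triangle inequality, it is enough to check the inequality ``$\leq$''. If $\gamma$ is defined on an interval containing $s$ and $t$, in either order, we put
\[
\gamma^{s,t}(\lambda)\coloneqq\gamma\big((1-\lambda)s+\lambda t\big),\qquad\lambda\in[0,1].
\]
For a geodesic $\gamma$ we have
\begin{equation}\label{eq:self}
d\big(\gamma^{s,t}(\lambda),\gamma^{s',t'}(\lambda)\big)=\big|(1-\lambda)(s-s')+\lambda(t-t')\big|\,d(\gamma(0),\gamma(1)),
\end{equation}
which is a convex function of $\lambda$. Following \cite{DL15}, a geodesic $\gamma$ is \emph{straight} if $t\mapsto d(z,\gamma(t))$ is convex for every $z\in Z$.

\begin{definition}[Bicombings]
A \emph{geodesic bicombing} $\sigma$ on $Z$ assigns to each $(x,y)\in Z\times Z$ a geodesic $\sigma_{xy}$ from $x$ to $y$. It is called
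\begin{enumerate}
\item \emph{conical} if $d(\sigma_{xy}(t),\sigma_{x'y'}(t))\leq(1-t)\,d(x,x')+t\,d(y,y')$ for all $x,y,x',y',t$;
\item \emph{convex} if $t\mapsto d(\sigma_{xy}(t),\sigma_{x'y'}(t))$ is convex for all $x,y,x',y'$;
\item \emph{consistent} if $(\sigma_{xy})^{s,t}=\sigma_{pq}$ whenever $s\leq t$, $p=\sigma_{xy}(s)$ and $q=\sigma_{xy}(t)$;
\item \emph{reversible} if $(\sigma_{xy})^{1,0}=\sigma_{yx}$ for all $x,y$.
\end{enumerate}
\end{definition}

\section{Selections of hyperspace-valued maps}\label{sec:selection}

Throughout this section $X$ is a metric space and $Z$ is an injective metric space.

\subsection{Moving balls and tubes}\label{sec:tubes}

We say that two set-valued maps $F$ and $G$ \emph{meet on} a set $S$ if $F(x)\cap G(x)\neq\emptyset$ for every $x\in S$. Inclusions and intersections of set-valued maps are understood pointwise.

\begin{definition}[Moving balls]
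A \emph{moving ball} in $Z$ over $X$ is a triple $\bb=(V,\eta,\phi)$, where $V\subseteq X$ is open and $\eta:\overline V\to Z$ and $\phi:\overline V\to[0,\infty)$ are maps. We call $V$ its \emph{domain} and regard $\bb$ as the set-valued map
\[
\bb(x)\coloneqq B(\eta(x),\phi(x)),\qquad x\in\overline V.
\]
For a constant $c\geq0$ we put $\bb^{c}\coloneqq(V,\eta,\phi+c)$.
\end{definition}

\begin{definition}[Coherent families]\label{def:coherent}
A family $\Bf$ of moving balls is \emph{coherent} if it has the following two properties.
\begin{enumerate}
\item If $\bb\in\Bf$ and $c\geq0$, then $\bb^c\in\Bf$.
\item If $\bb,\bb'\in\Bf$ have domains $V,V'$ and meet on $\partial(V\cap V')$, then they meet on $V\cap V'$.
\end{enumerate}
\end{definition}

Fix a coherent family $\Bf$ for the rest of the section.

\begin{definition}[Tubes]
A map $F:X\to\A(Z)$ is a \emph{$\Bf$-tube}, or simply a \emph{tube}, if for every $\bb\in\Bf$ with domain $V$,
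\[
F\text{ and }\bb\text{ meet on }\partial V\quad\Longrightarrow\quad F\text{ and }\bb\text{ meet on }V.
\]
A map $u:X\to Z$ \emph{obeys} $\Bf$ if $x\mapsto\{u(x)\}$ is a tube.
\end{definition}

Thus $u$ obeys $\Bf$ exactly when, for each $(V,\eta,\phi)\in\Bf$, the inequality $d(u,\eta)\leq\phi$ on $\partial V$ implies the same inequality on $V$. No continuity is assumed in any of these definitions.

\begin{lemma}[Constructions of tubes]\label{lm:tubes}
\leavevmode
\begin{enumerate}
\item Let $\{F_i\}_{i\in I}$ be a nonempty family of tubes, any two of which meet on $X$. Then $\bigcap_iF_i$ is a tube.
\item If $u$ obeys $\Bf$ and $r\geq0$, then $x\mapsto B(u(x),r)$ is a tube.
\item Let $\eta:X\to Z$ and $\phi:X\to[0,\infty)$. Suppose that $(V,\eta|_{\overline V},\phi|_{\overline V})\in\Bf$ whenever $V$ is the domain of a member of $\Bf$. Then $x\mapsto B(\eta(x),\phi(x))$ is a tube.
\end{enumerate}
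\end{lemma}

\begin{proof}
For item 1, put $F\coloneqq\bigcap_iF_i$. Its values are admissible by Lemma~\ref{lm:helly}. Suppose that $F$ meets $\bb\in\Bf$ on the boundary of the domain $V$ of $\bb$. Then so does each $F_i$, and hence each $F_i$ meets $\bb$ on $V$. For $x\in V$, the sets $F_i(x)$ and $\bb(x)$ therefore intersect pairwise. By Lemma~\ref{lm:helly} they have a common point.

For item 2, by \eqref{eq:meet} the ball $B(u(x),r)$ intersects $\bb(x)$ if and only if $u(x)\in\bb^r(x)$. Since $\bb^r\in\Bf$, the assertion follows.

Item 3 is property 2 of Definition~\ref{def:coherent} with $V=V'$.
\end{proof}

\subsection{Minimal tubes}

A tube is \emph{minimal} if it contains no other tube.

\begin{lemma}\label{lm:zorn}
Every tube contains a minimal tube.
\end{lemma}

\begin{proof}
Any two tubes in a chain meet on $X$. So the intersection of a nonempty chain of tubes is a tube by Lemma~\ref{lm:tubes}, and Zorn's lemma applies.
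\end{proof}

By definition, the property of \emph{meeting} a moving ball passes from the boundary of its domain to the interior. For minimal tubes, the same is true of the property of \emph{being contained} in it.

\begin{proposition}[Inclusion principle]\label{prop:inclusion}
Let $F$ be a minimal tube and let $\bb\in\Bf$ have domain $V$. If $F(x)\subseteq\bb(x)$ for all $x\in\partial V$, then $F(x)\subseteq\bb(x)$ for all $x\in V$.
\end{proposition}

\begin{proof}
The maps $F$ and $\bb$ meet on $\partial V$, hence on $V$. So the formula
\[
F'(x)\coloneqq\begin{cases}F(x)\cap\bb(x),&x\in V,\\ F(x),&x\notin V,\end{cases}
\]
defines a map $F':X\to\A(Z)$ with $F'\subseteq F$. It suffices to show that $F'$ is a tube, because minimality then gives $F'=F$.

Let $\bb'\in\Bf$ have domain $V'$, and suppose that $F'$ and $\bb'$ meet on $\partial V'$. Since $F\supseteq F'$ and $F$ is a tube,
\begin{equation}\label{eq:Fmeets}
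F\text{ and }\bb'\text{ meet on }\overline{V'}.
\end{equation}

\begin{claim}\label{clm:meet}
The moving balls $\bb$ and $\bb'$ meet on $V\cap V'$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:meet}]
By coherence it is enough to consider a point $x\in\partial(V\cap V')$. Such a point lies in $\overline V\cap\overline{V'}$ but not in $V\cap V'$. There are two cases.
\begin{enumerate}
\item If $x\notin V$, then $x\in\partial V$, so $F(x)\subseteq\bb(x)$. By \eqref{eq:Fmeets}, $F(x)$ intersects $\bb'(x)$.
\item If $x\in V$, then $x\in\partial V'$. So $F'(x)$ intersects $\bb'(x)$, and $F'(x)\subseteq\bb(x)$ by the definition of $F'$.
\end{enumerate}
In both cases $\bb(x)\cap\bb'(x)\neq\emptyset$.
\end{proof}

Now let $x\in V'$. If $x\notin V$, then $F'(x)=F(x)$ intersects $\bb'(x)$ by \eqref{eq:Fmeets}. If $x\in V$, then the three admissible sets $F(x)$, $\bb(x)$ and $\bb'(x)$ intersect pairwise, by the first sentence of the proof, \eqref{eq:Fmeets} and Claim~\ref{clm:meet}. By Lemma~\ref{lm:helly} they have a common point, which lies in $F'(x)\cap\bb'(x)$. Thus $F'$ is a tube.
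\end{proof}

\paragraph{Proof of Theorem~\ref{thm:selection}.} The inclusion principle says precisely that the centers of a minimal tube form a tube again. This forces the diameters to vanish.

\thmselection*

\begin{proof}
By Lemma~\ref{lm:zorn} there is a minimal tube $F\subseteq F_0$. Let $D\coloneqq\sup_x\diam\,F(x)$, which is finite, and let $c\coloneqq D/2$. Define
\[
C(x)\coloneqq\bigcap_{e\in F(x)}B(e,c),\qquad x\in X.
\]
The balls in this intersection intersect pairwise by \eqref{eq:meet}, and each of them intersects $F(x)$. By Lemma~\ref{lm:helly}, $C(x)$ is admissible and intersects $F(x)$.

For $\bb\in\Bf$ with domain $V$ and $x\in\overline V$, we have
\begin{equation}\label{eq:center}
C(x)\cap\bb(x)\neq\emptyset\quad\Longleftrightarrow\quad F(x)\subseteq\bb^c(x).
\end{equation}
Indeed, the forward implication is the triangle inequality. Conversely, if $F(x)\subseteq\bb^c(x)$, then $\bb(x)$ intersects $B(e,c)$ for every $e\in F(x)$ by \eqref{eq:meet}, and Lemma~\ref{lm:helly} applies.

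Suppose that $C$ and $\bb$ meet on $\partial V$. By \eqref{eq:center}, $F\subseteq\bb^c$ on $\partial V$. Since $\bb^c\in\Bf$, Proposition~\ref{prop:inclusion} gives $F\subseteq\bb^c$ on $V$. By \eqref{eq:center} again, $C$ and $\bb$ meet on $V$. Hence $C$ is a tube.

By Lemma~\ref{lm:tubes}, $F\cap C$ is a tube, so $F\subseteq C$ by minimality. This means that any two points of $F(x)$ are at distance at most $c$, for every $x$. Therefore $D\leq D/2$, that is, $D=0$. Each $F(x)$ is thus a singleton $\{u(x)\}$, and $u$ is the required map.
\end{proof}

\section{Absolutely minimal Lipschitz extensions}\label{sec:amle}

In this section $X$ is a length space and $Y\subseteq X$ is a nonempty closed set. Except in Corollary~\ref{coro:char}, $Z$ is assumed to be injective.

\subsection{Comparison with cones}

\begin{definition}[Cone balls]
Let $\Cf$ be the family of all moving balls $(V,z,\phi)$ such that $V\subseteq X\setminus Y$ is open, the center $z\in Z$ is constant, and the radius is a nonnegative function on $\overline V$ of the form
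\[
\phi=a+b\,d(\cdot,p),\qquad a\in\R,\quad b\geq0,\quad p\in X\setminus V.
\]
\end{definition}

A map $u$ obeys $\Cf$ when each function $d(z,u(\cdot))$ satisfies comparison with cones from above in $X\setminus Y$, in the spirit of \cite{CEG01}. For tree-valued maps a condition of this form was introduced in \cite{NS12}.

\begin{lemma}\label{lm:Ccoherent}
The family $\Cf$ is coherent. Moreover, for $z\in Z$, $y\in Y$ and $a,b\geq0$, the map $x\mapsto B(z,a+b\,d(x,y))$ is a $\Cf$-tube.
\end{lemma}

\begin{proof}
Property 1 of Definition~\ref{def:coherent} is clear. Let $(V,z,a+b\,d(\cdot,p))$ and $(V',z',a'+b'\,d(\cdot,p'))$ belong to $\Cf$. By \eqref{eq:meet}, they intersect at a point $x\in\overline V\cap\overline{V'}$ if and only if
\[
b\,d(x,p)+b'\,d(x,p')\geq d(z,z')-a-a'.
\]
Neither $p$ nor $p'$ lies in $W\coloneqq V\cap V'$, so property 2 follows from Lemma~\ref{lm:cones}. The last assertion is item 3 of Lemma~\ref{lm:tubes}, since $y$ lies outside the domain of every member of $\Cf$.
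\end{proof}

The next lemma is the standard argument from the scalar theory.

\begin{lemma}\label{lm:comparison}
Let $u:X\to Z$ obey $\Cf$, and suppose that $f\coloneqq u|_Y$ is Lipschitz. Then $u$ is an AMLE of $f$.
\end{lemma}

\begin{proof}
Let $U\subseteq X\setminus Y$ be open and put $\ell\coloneqq\Lip_{\partial U}(u)$. To prove \eqref{eq:amle} we may assume $\ell<\infty$. For $p\in\partial U$, the moving ball $(U,u(p),\ell\,d(\cdot,p))$ belongs to $\Cf$ and contains $u(x)$ at each $x\in\partial U$. Hence
\begin{equation}\label{eq:boundary}
d(u(x),u(p))\leq\ell\,d(x,p)\qquad\text{for all }x\in\overline U,\ p\in\partial U.
\end{equation}
Now let $q\in U$ and $V\coloneqq U\setminus\{q\}$. Then $\partial V\subseteq\partial U\cup\{q\}$. By \eqref{eq:boundary}, the moving ball $(V,u(q),\ell\,d(\cdot,q))\in\Cf$ contains $u(x)$ at each $x\in\partial V$, and therefore at each $x\in V$. Together with \eqref{eq:boundary}, this gives $\Lip_{\overline U}(u)\leq\ell$. The opposite inequality is trivial.

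Put $L\coloneqq\Lip_Y(f)$ and take $U=X\setminus Y$. Since $\partial U\subseteq Y$, we get $\Lip_U(u)\leq L$. For $y\in Y$, comparison with $(U,f(y),L\,d(\cdot,y))$ gives $d(u(x),f(y))\leq L\,d(x,y)$ for all $x\in U$. Thus $\Lip_X(u)=L$.
\end{proof}

\subsection{Existence}

For a Lipschitz map $f:Y\to Z$ with $L\coloneqq\Lip_Y(f)$, define
\[
F_f(x)\coloneqq\bigcap_{y\in Y}B\big(f(y),L\,d(x,y)\big),\qquad x\in X.
\]

\begin{remark}[Relation with displacement interpolation]
A point $e$ lies in $F_f(x)$ exactly when $f$ extends to an $L$-Lipschitz map on $Y\cup\{x\}$ with value $e$ at $x$. Since $Z$ is injective, such a map extends further to $X$. So $F_f(x)$ is the set of values at $x$ of all $L$-Lipschitz extensions of $f$. For $X=[0,1]$ and $Y=\{0,1\}$, this is the Hausdorff geodesic \eqref{eq:serra} between $\{f(0)\}$ and $\{f(1)\}$, described as in \cite{MW21}.
\end{remark}

\begin{lemma}\label{lm:Ff}
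The map $F_f$ is a $\Cf$-tube. It satisfies $F_f(y)=\{f(y)\}$ for $y\in Y$, and $\diam\,F_f(x)\leq2L\,d(x,Y)$ for $x\in X$.
\end{lemma}

\begin{proof}
Each map $x\mapsto B(f(y),L\,d(x,y))$ is a tube by Lemma~\ref{lm:Ccoherent}. Any two of them meet on $X$ by \eqref{eq:meet}, because
\[
d(f(y),f(y'))\leq L\,d(y,y')\leq L\,d(x,y)+L\,d(x,y').
\]
So $F_f$ is a tube by Lemma~\ref{lm:tubes}. The other assertions are immediate from the definition.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:amle}.} Let $\mathcal S(f)$ be the set of extensions of $f$ to $X$ which obey $\Cf$. By Lemma~\ref{lm:comparison}, all of its members are AMLEs. We show that it is nonempty.

\thmamle*

\begin{proof}
If $\sup_xd(x,Y)<\infty$, put $F_0\coloneqq F_f$. Otherwise $f(Y)$ is bounded, and we choose a closed ball $K\supseteq f(Y)$. The constant map with value $K$ is a tube, by Lemma~\ref{lm:Ccoherent} with $b=0$. It meets each of the tubes $x\mapsto B(f(y),L\,d(x,y))$ on $X$, since both contain $f(y)$. So $F_0\coloneqq F_f\cap K$ is a tube by Lemma~\ref{lm:tubes}.

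In both cases the diameters of the values of $F_0$ are uniformly bounded, and $F_0(y)=\{f(y)\}$ for $y\in Y$. Theorem~\ref{thm:selection} provides a selection $u$ of $F_0$ which obeys $\Cf$. Then $u\in\mathcal S(f)$, and $u$ is an AMLE of $f$ by Lemma~\ref{lm:comparison}.
\end{proof}

\begin{coro}[Characterization of injectivity]\label{coro:char}
A nonempty bounded complete metric space $Z$ is injective if and only if every Lipschitz map from a nonempty closed subset of a length space to $Z$ has an AMLE.
\end{coro}

\begin{proof}
One direction is Theorem~\ref{thm:amle}. For the other, embed $Z$ isometrically in the Banach space $\ell_\infty(Z)$. The image is closed because $Z$ is complete. An AMLE of the identity of $Z$ is a $1$-Lipschitz retraction of $\ell_\infty(Z)$ onto $Z$, and a $1$-Lipschitz retract of an injective space is injective.
\end{proof}

\begin{remark}[Failure of uniqueness]\label{rmk:nonunique}
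For $X=[0,1]$ and $Y=\{0,1\}$, the AMLEs of $f$ are the geodesics from $f(0)$ to $f(1)$. These are already non-unique in $\ell_\infty^2$. The set $\mathcal S(f)$ consists of the straight geodesics among them. It too can have more than one element, even for compact injective $Z$, by \cite[Example 3.5]{DL15}.
\end{remark}

\subsection{Stability and equivariance}

In the absence of uniqueness, one can ask for extensions that are chosen in a controlled way. The following lemma allows this.

\begin{lemma}[Prescribed distances]\label{lm:prescribed}
Let $f:Y\to Z$ be Lipschitz. Let $\{u_i\}_{i\in I}$ be a nonempty family of maps which obey $\Cf$, and let $r_i\geq0$ be numbers such that
\[
d_\infty(u_i,u_j)\leq r_i+r_j\quad\text{and}\quad d_\infty(u_i|_Y,f)\leq r_i\qquad\text{for all }i,j\in I.
\]
Then there is $u\in\mathcal S(f)$ with $d_\infty(u,u_i)\leq r_i$ for all $i\in I$.
\end{lemma}

\begin{proof}
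By Lemma~\ref{lm:tubes}, the maps $G_i(x)\coloneqq B(u_i(x),r_i)$ are tubes. Any two of them meet on $X$ by \eqref{eq:meet}. Let $L\coloneqq\Lip_Y(f)$ and $y\in Y$. The inequality
\[
d(u_i(x),f(y))\leq r_i+L\,d(x,y)
\]
holds for $x\in Y$ by assumption. It then holds for $x\in X\setminus Y$, because $u_i$ obeys $\Cf$. So $G_i$ meets each of the tubes $x\mapsto B(f(y),L\,d(x,y))$ on $X$.

By Lemma~\ref{lm:tubes}, $F_f\cap\bigcap_iG_i$ is a tube. Its values have diameter at most $2\inf_ir_i$. The map $u$ given by Theorem~\ref{thm:selection} has the required properties.
\end{proof}

\begin{proposition}[Stability]\label{prop:stable}
One can assign to every bounded Lipschitz map $f:Y\to Z$ an AMLE $u_f$ in such a way that $d_\infty(u_f,u_g)\leq d_\infty(f,g)$ for all $f$ and $g$.
\end{proposition}

\begin{proof}
Well-order the bounded Lipschitz maps $Y\to Z$. We choose $u_f\in\mathcal S(f)$ by transfinite recursion. For the first map we use the proof of Theorem~\ref{thm:amle}. For any later map $f$, we apply Lemma~\ref{lm:prescribed} to the maps $u_g$ already chosen, with $r_g\coloneqq d_\infty(f,g)$. Its hypotheses hold because $u_g|_Y=g$ and $d_\infty(u_g,u_{g'})\leq d_\infty(g,g')\leq r_g+r_{g'}$.
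\end{proof}

\begin{proposition}[Equivariance]\label{prop:equivariant}
Under the hypotheses of Theorem~\ref{thm:amle}, $(\mathcal S(f),d_\infty)$ is a bounded injective metric space. Consequently, if a group $G$ acts by isometries on $X$ and on $Z$, leaves $Y$ invariant, and $f$ is $G$-equivariant, then $f$ has a $G$-equivariant AMLE.
\end{proposition}

\begin{proof}
The set $\mathcal S(f)$ is nonempty by the proof of Theorem~\ref{thm:amle}. Each $u\in\mathcal S(f)$ is a $\Lip_Y(f)$-Lipschitz extension of $f$, and hence a selection of $F_f$. If a closed ball $K$ contains $f(Y)$, then it contains $u(X)$, by comparison with the constant moving ball $K$ on $X\setminus Y$. So $\mathcal S(f)$ is bounded under either hypothesis. It is injective by Lemma~\ref{lm:prescribed} and Theorem~\ref{thm:AP}.

The family $\Cf$ is invariant under $G$, so $(g\cdot u)(x)\coloneqq g\,u(g^{-1}x)$ defines an isometric action on $\mathcal S(f)$. By Theorem~\ref{thm:fixed} this action has a fixed point, which is an equivariant AMLE.
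\end{proof}

\section{Convex bicombings}\label{sec:bicombing}

We now apply Theorem~\ref{thm:selection} with $X=[0,1]$. The centers of the moving balls are no longer constant: they run along the geodesics which have already been chosen.

\subsection{Convex systems and Hausdorff geodesics}

\begin{definition}[Convex systems]\label{def:system}
A set $\F$ of geodesics in a metric space $Z$ is a \emph{convex system} if
\begin{enumerate}
\item $\F$ contains all constant curves in $Z$;
\item $\gamma^{s,t}\in\F$ for all $\gamma\in\F$ and $s,t\in[0,1]$;
\item $\lambda\mapsto d(\gamma(\lambda),\gamma'(\lambda))$ is convex for all $\gamma,\gamma'\in\F$.
\end{enumerate}
\end{definition}

The geodesics of a consistent, reversible and convex bicombing form a convex system.

Fix a convex system $\F$ in an injective space $Z$. Let $\Bf_\F$ be the family of moving balls $((s,t),\eta,\phi)$ over $[0,1]$ such that $0\leq s<t\leq1$, the center $\eta:[s,t]\to Z$ satisfies $\eta^{s,t}\in\F$, and the radius $\phi:[s,t]\to[0,\infty)$ is affine.

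\begin{lemma}\label{lm:Bcoherent}
The family $\Bf_\F$ is coherent.
\end{lemma}

\begin{proof}
Property 1 of Definition~\ref{def:coherent} is clear. Let $(V,\eta,\phi)$ and $(V',\eta',\phi')$ belong to $\Bf_\F$, with $V\cap V'=(s,t)$ nonempty. By item 2 of Definition~\ref{def:system}, both $\eta^{s,t}$ and $(\eta')^{s,t}$ lie in $\F$. So $d(\eta,\eta')-\phi-\phi'$ is convex on $[s,t]$. If this function is nonpositive at $s$ and $t$, then it is nonpositive on $(s,t)$. By \eqref{eq:meet}, this is property 2.
\end{proof}

Let $x,y\in Z$ and $\rho\coloneqq d(x,y)$. The map \eqref{eq:serra} for the sets $\{x\}$ and $\{y\}$ is
\[
F_{xy}(t)\coloneqq B(x,t\rho)\cap B(y,(1-t)\rho),\qquad t\in[0,1].
\]

\begin{lemma}[Tubes are Hausdorff geodesics]\label{lm:hausdorff}
The map $F_{xy}$ is a $\Bf_\F$-tube. Every $\Bf_\F$-tube $F\subseteq F_{xy}$ satisfies $F(0)=\{x\}$, $F(1)=\{y\}$ and
\[
\dH(F(s),F(t))\leq|s-t|\,\rho\qquad\text{for all }s,t\in[0,1].
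\]
\end{lemma}

\begin{proof}
Since $\F$ contains the constant curves, $t\mapsto B(x,t\rho)$ and $t\mapsto B(y,(1-t)\rho)$ are tubes by item 3 of Lemma~\ref{lm:tubes}. They meet on $[0,1]$ by \eqref{eq:meet}, so $F_{xy}$ is a tube.

Let $F\subseteq F_{xy}$ be a tube. The values at $0$ and $1$ are forced by the inclusion. Let $s<t$ and $e\in F(s)$. Consider the moving ball with domain $(s,1)$, constant center $e$ and radius $\tau\mapsto(\tau-s)\rho$. It intersects $F$ at $\tau=s$. It also does so at $\tau=1$, because $d(e,y)\leq(1-s)\rho$. Hence it intersects $F$ at $\tau=t$, which gives $d(e,F(t))\leq(t-s)\rho$. The same argument on $(0,t)$ shows that $d(e,F(s))\leq(t-s)\rho$ for $e\in F(t)$.
\end{proof}

\begin{proposition}[Adding one geodesic]\label{prop:add}
For any $x,y\in Z$ there is a convex system $\F'\supseteq\F$ which contains a geodesic from $x$ to $y$.
\end{proposition}

\begin{proof}
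The values of $F_{xy}$ have diameter at most $\rho$. By Lemmas~\ref{lm:Bcoherent} and~\ref{lm:hausdorff} and Theorem~\ref{thm:selection}, $F_{xy}$ has a selection $u$ which obeys $\Bf_\F$. Applying Lemma~\ref{lm:hausdorff} to the tube $t\mapsto\{u(t)\}$, we see that $u$ is a geodesic from $x$ to $y$. Put
\[
\F'\coloneqq\F\cup\{u^{s,t}:\ s,t\in[0,1]\}.
\]
Items 1 and 2 of Definition~\ref{def:system} hold for $\F'$. Item 3 holds for two members of $\F$ by assumption, and for two subsegments of $u$ by \eqref{eq:self}. It remains to show that
\[
h(\lambda)\coloneqq d\big(u^{s,t}(\lambda),\gamma(\lambda)\big)
\]
is convex for $\gamma\in\F$ and $s,t\in[0,1]$. If $s=t$, then $u^{s,t}$ is constant and belongs to $\F$. The case $s>t$ reduces to the case $s<t$ by reversing both curves, since $\gamma^{1,0}\in\F$.

So let $s<t$ and $0\leq\alpha<\beta\leq1$. Put $s'\coloneqq(1-\alpha)s+\alpha t$ and $t'\coloneqq(1-\beta)s+\beta t$. Define $\eta:[s',t']\to Z$ by $\eta^{s',t'}=\gamma^{\alpha,\beta}$, and let $\phi$ be the affine function with $\phi(s')=h(\alpha)$ and $\phi(t')=h(\beta)$. Then $((s',t'),\eta,\phi)\in\Bf_\F$, and $d(u,\eta)=\phi$ at $s'$ and $t'$. Since $u$ obeys $\Bf_\F$, we get $d(u,\eta)\leq\phi$ on $[s',t']$. In terms of $h$, this reads
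\[
h\big((1-\theta)\alpha+\theta\beta\big)\leq(1-\theta)\,h(\alpha)+\theta\,h(\beta)\qquad\text{for all }\theta\in[0,1].
\]
Thus $h$ is convex.
\end{proof}

\subsection{Completion of convex systems}

\begin{theorem}[Extension of partial bicombings]\label{thm:extension}
Let $\F$ be a convex system in an injective metric space $Z$. Then $Z$ has a consistent, reversible and convex bicombing $\sigma$ such that $\sigma_{\gamma(0)\gamma(1)}=\gamma$ for every $\gamma\in\F$.
\end{theorem}

\begin{proof}
The union of a nonempty chain of convex systems is a convex system. By Zorn's lemma, $\F$ is contained in a maximal one, say $\mathcal G$. By Proposition~\ref{prop:add} and maximality, any $x,y\in Z$ are joined by a member of $\mathcal G$. This member is unique, because a nonnegative convex function on $[0,1]$ which vanishes at both endpoints vanishes identically. Call it $\sigma_{xy}$.

The bicombing $\sigma$ is convex by item 3 of Definition~\ref{def:system}. For all $s,t\in[0,1]$, the curve $(\sigma_{xy})^{s,t}$ lies in $\mathcal G$ by item 2. By uniqueness, it is the selected geodesic from $\sigma_{xy}(s)$ to $\sigma_{xy}(t)$. So $\sigma$ is consistent and reversible. The last assertion also follows from uniqueness.
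\end{proof}

\paragraph{Proof of Theorem~\ref{thm:bicombing}.}

\thmbicombing*

\begin{proof}
The constant curves form a convex system. Apply Theorem~\ref{thm:extension}.
\end{proof}

\paragraph{Consequences of Theorem~\ref{thm:extension}.} Other choices of the initial system give further information.

\begin{coro}\label{coro:straight}
A geodesic in an injective space $Z$ belongs to some consistent, reversible and convex bicombing if and only if it is straight. In particular, any two points of $Z$ are joined by a straight geodesic, and $Z$ has exactly one such bicombing if and only if straight geodesics are determined by their endpoints.
\end{coro}

\begin{proof}
The geodesics of a convex bicombing $\sigma$ are straight, because each $\sigma_{zz}$ is constant. Conversely, let $\gamma$ be straight. By \eqref{eq:self}, the curves $\gamma^{s,t}$ together with the constant curves form a convex system, and Theorem~\ref{thm:extension} applies. The remaining assertions follow from this and Theorem~\ref{thm:bicombing}.
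\end{proof}

Basso \cite[Theorem 1.2]{Bas20} proved that a reversible conical bicombing extends to a conical bicombing on the injective hull. The next corollary is the corresponding statement for consistent convex bicombings.

\begin{coro}\label{coro:hull}
Every consistent, reversible and convex bicombing on a metric space $M$ extends to a consistent, reversible and convex bicombing on $E(M)$.
\end{coro}

\begin{proof}
Let $\gamma$ be a geodesic of the given bicombing and let $z\in E(M)$. By \eqref{eq:hull},
\[
d(z,\gamma(t))=\sup_{v\in M}\big(d(\gamma(t),v)-d(z,v)\big).
\]
This is a supremum of convex functions of $t$, so $\gamma$ is straight in $E(M)$, as was observed in \cite{DL15}. Hence the geodesics of the bicombing, together with the constant curves in $E(M)$, form a convex system. Apply Theorem~\ref{thm:extension}.
\end{proof}

\section{Discussion}\label{sec:discussion}

Earlier constructions of absolutely minimal extensions and of convex bicombings relied on the order of $\R$, on the structure of trees, or on compactness. Passing to maps into the hyperspace of admissible sets supplies an order, namely inclusion, for every injective target. The Helly property makes this order well enough behaved for Perron's method, and the Chebyshev center argument leads back to single-valued maps.

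\subsection*{Some open problems}

\paragraph{Unbounded data.} Theorem~\ref{thm:amle} does not cover the case in which both $f$ and $d(\cdot,Y)$ are unbounded. Minimal tubes and the inclusion principle are still available there, but the last step of the proof of Theorem~\ref{thm:selection} needs a uniform bound on the diameters. By Lemma~\ref{lm:prescribed}, it would suffice to find one map which obeys $\Cf$ and stays within bounded distance of $f$ on $Y$. Does every Lipschitz map from a closed subset of a length space to an injective space have an AMLE?

\paragraph{Uniqueness in finite dimensions.} Straight geodesics are unique in spaces of finite combinatorial dimension \cite{DL15}, and AMLEs into finite trees are unique on locally compact length spaces \cite{NS12}. Is $\mathcal S(f)$ a single point whenever $f$ is bounded and $Z$ is injective of finite combinatorial dimension?

\paragraph{Equivariant bicombings.} Proposition~\ref{prop:add} works because a geodesic is automatically compatible with its own subsegments, by \eqref{eq:self}. There is no such reason for it to be compatible with its images under isometries, and we do not claim that the bicombing in Theorem~\ref{thm:bicombing} is equivariant. Can it be chosen equivariant under the full isometry group of an arbitrary injective space?

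\end{document}
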